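\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Hydrodynamic limits with non-convex potentials]{Hydrodynamic limits of anharmonic crystals\\ with non-convex potentials}
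\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; Secondary 82C24, 74A25, 74B20}
\keywords{hydrodynamic limit, relative entropy, $\nabla\phi$ model, non-convex potential, elastodynamics}

\begin{abstract}
We study hydrodynamic limits of gradient lattice models at positive temperature in any dimension, assuming neither convexity of the potential nor uniqueness of the Gibbs states. For the Ginzburg--Landau $\nabla\phi$ dynamics, we extend the theorem of Funaki and Spohn to potentials subject only to polynomial growth and coercivity conditions. The result holds at all temperatures and for all times, also when phases coexist. For Newton's equations with local alignment and noise, we derive nonlinear elastodynamics. This limit holds as long as the macroscopic solution is classical and its strain stays where the free energy is smooth and strictly quasiconvex. The proofs combine entropy inequalities with the fact that Gibbs states with the same tilt carry the same stress.
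\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lattice models whose energy depends only on differences of nearby displacements give the simplest microscopic description of a crystal surface or an elastic solid. At positive temperature, the displacement is expected to follow a deterministic equation on large scales, with a constitutive law given by equilibrium statistical mechanics. In dimension two and higher, almost all rigorous results of this kind require a convex interaction. This is a serious restriction, because it excludes both phase transitions and crystals that can be rotated at no cost. The purpose of this paper is to remove it.

Let $d,m\ge1$, $\T_N=(\Z/N\Z)^d$ and $\T=(\R/\Z)^d$. Fix a finite set $A\subset\Z^d\setminus\{0\}$ containing the unit vectors $e_1,\dots,e_d$. The energy of a displacement $\phi:\T_N\to\R^m$ is
\begin{equation}\label{eq:H}
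H(\phi)=\sum_{x\in\T_N}V(D\phi(x)),\qquad D\phi(x)=(\phi_{x+a}-\phi_x)_{a\in A}.
\end{equation}
Throughout, $V$ is of class $C^2$ and, for some $r\ge2$ and $c,C>0$,
\begin{equation}\label{eq:V}
V(\xi)\ge c|\xi|^r-C,\qquad |V''(\xi)|\le C(1+|\xi|)^{r-2}.
\end{equation}
The temperature is set to one; other values are obtained by multiplying $V$ by a constant. We write $\pa_x$ for $\pa/\pa\phi_x$.

We consider two dynamics, both in macroscopic time. The first is the Ginzburg--Landau $\nabla\phi$ model
\begin{equation}\label{eq:GL}
d\phi_x=-N^2\pa_xH\,dt+\sqrt2\,N\,dB_x .
\end{equation}
The second is Newton's law with local alignment and noise,
\begin{equation}\label{eq:Newton}
\begin{aligned}
d\phi_x&=Np_x\,dt,\\
dp_x&=-N\pa_xH\,dt+N\gamma\sum_{z\sim x}(p_z-p_x)\,dt+\sqrt{2N\gamma}\sum_{z\sim x}dB_{xz}.
\end{aligned}
\end{equation}
Here $B_x$ and $B_{xz}=-B_{zx}$ are independent Brownian motions in $\R^m$, attached to sites and to nearest-neighbour edges. The last two terms in \eqref{eq:Newton} form a heat bath that conserves momentum. Its strength $\gamma=\gamma_N$ may tend to zero.

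We are interested in the limit as $N\to\infty$ of
$$y^N(t,X)=N^{-1}\phi_{\lfloor NX\rfloor}(t),\qquad X\in\T .$$
Let $W(F)$ be the free energy per site at strain $F\in\R^{m\times d}$; for $m=1$ it is called the surface tension. We shall prove that \eqref{eq:GL} with $m=1$ leads to
\begin{equation}\label{eq:par}
\pa_ty=\Div W'(\na y),
\end{equation}
and that \eqref{eq:Newton} leads to isothermal elastodynamics,
\begin{equation}\label{eq:el}
\pa_t^2y=\Div W'(\na y).
\end{equation}
The precise statements are Theorems \ref{thm:GL} and \ref{thm:el}.

The limit \eqref{eq:par} was established by Funaki and Spohn \cite{FS} for uniformly convex potentials. It was quantified in \cite{AD} and extended to some degenerate convex potentials in \cite{Dario}. The argument of \cite{FS} rests on the uniqueness of the ergodic Gibbs state with a given tilt. Deuschel, Nishikawa and Vignaud \cite{DNV} reached non-convex potentials in the high temperature regime of \cite{CD}, where uniqueness persists. In general uniqueness is false, as Biskup and Koteck\'y showed \cite{BK}, and to our knowledge the general non-convex case has remained open.

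The passage from atoms to nonlinear elasticity is among the problems listed by Ball \cite{Ball}. At zero temperature, the dynamics is treated in \cite{EM,OT}. At positive temperature, the static theory is developed in \cite{KL,ABKM}. Following the work of Olla, Varadhan and Yau on gases \cite{OVY}, hyperbolic limits have been proved for noisy anharmonic chains \cite{BO,Fritz,MO}, whose Gibbs states are product measures. We know of no earlier derivation of \eqref{eq:el} for an anharmonic crystal at positive temperature with $d\ge2$.

Our strategy is the one used by Karper, Mellet and Trivisa \cite{KMT} for a kinetic flocking equation with strong local alignment and noise. It builds on the relative entropy of Dafermos \cite{Daf} and DiPerna \cite{DiP}, and has three parts. A minimization principle transfers the microscopic entropy inequality to the macroscopic variables. The dissipation controls the error in the macroscopic flux. The relative entropy is then formed at the macroscopic level. Unlike Yau's method \cite{Yau}, this does not use a local Gibbs state as a reference measure. It needs only the free energy and the mean flux of the equilibria, and both can be found without classifying the Gibbs states.

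Several ingredients are borrowed. The variational description of gradient Gibbs states and the quasiconvexity of $W$ go back to Sheffield \cite{Sh} and to Koteck\'y and Luckhaus \cite{KL}. Identifying a stress through a variational principle is in the spirit of the virial theorem in \cite{OVY}. The local equilibrium arguments follow \cite{GPV,FFL}. For convex $V$, the identities \eqref{eq:closure} below and their use in an $L^2$ estimate appear in \cite{FS}. The use of quasiconvexity in a relative entropy estimate is due to Koumatos and Spirito \cite{KS}. We prove all of these in the form we need.

\subsection{Formal derivation of \eqref{eq:par} and \eqref{eq:el}}
We identify a matrix $G$ with the displacement $x\mapsto Gx$, and define the microscopic stress by
$$S(\xi)=\sum_{a\in A}\frac{\pa V}{\pa\xi_a}(\xi)\otimes a,\qquad\text{so that}\quad V'(\xi)\cdot DG=S(\xi):G .$$
For smooth $\zeta$, summation by parts gives
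$$\sum_x\zeta(x/N)\cdot N\pa_xH\approx\sum_xS(D\phi(x)):\na\zeta(x/N).$$
Hence \eqref{eq:GL} and \eqref{eq:Newton} should become $\pa_ty=\Div\bar S$ and $\pa_t^2y=\Div\bar S$, where $\bar S$ is the local average of $S$.

Suppose that the system is locally in a Gibbs state $\mu$ with tilt $F$, and that the free energy of $\mu$ is $W(F)$. Adding $Gx$ to the displacement changes the tilt to $F+G$ and leaves the entropy unchanged. Since $W(F+G)$ is the least free energy at that tilt,
\begin{equation}\label{eq:touch}
W(F+G)-W(F)\le\int\big(V(D\phi+DG)-V(D\phi)\big)\,d\mu .
\end{equation}
The two sides agree at $G=0$, so their derivatives agree there. This gives $\bar S=W'(F)$.

\begin{remark}
The argument does not ask which phase $\mu$ belongs to. Phases with the same tilt may differ in energy, entropy and correlations, but not in stress. This is why \eqref{eq:par} survives phase coexistence.
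\end{remark}

\subsection*{Organization of the paper}
Section \ref{sec:ex} collects the entropy inequalities and the facts we need about $W$ and the limit equations. The main results are stated in Section \ref{sec:main} and proved in Sections \ref{sec:GL} and \ref{sec:el}. The statements about $W$ are proved in Appendix \ref{app}.

\section{Existence theory}\label{sec:ex}

The time $T>0$ is fixed, and constants $c,C>0$ do not depend on $N$. We write $\av{a}=N^{-d}\sum_{x\in\T_N}\E\,a_x$. Inside the brackets, functions on $\T$ are evaluated at $x/N$. The matrix with columns $\phi_{x+e_j}-\phi_x$ is denoted by $\na\phi(x)$, and $\|\cdot\|_q$ is the norm of $L^q(\T)$.

When dealing with \eqref{eq:GL} we also assume
\begin{equation}\label{eq:diss}
V'(\xi)\cdot\xi\ge c|\xi|^r-C .
\end{equation}
Both systems have locally Lipschitz coefficients. Their solutions are global, by It\^o's formula for $|\phi|^2$ in the case of \eqref{eq:GL} and for $H+\frac12|p|^2$ in the case of \eqref{eq:Newton}.

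\subsection{Entropy inequalities}
Let $g$ be the density of $\phi$. The configurational entropy and its dissipation under \eqref{eq:GL} are
$$\cP_N=N^{-d}\int g\,(\log g+H),\qquad \cI_N=N^{-d}\sum_x\int\frac1g\,|\pa_xg+g\,\pa_xH|^2 .$$
For \eqref{eq:Newton}, let $f$ be the density of $(\phi,p)$. Given a continuous $v:\T\to\R^m$, set
$$\cK_N[v]=N^{-d}\int f\log\frac{f}{gM_v}\ \ge0,\qquad M_v=\prod_x(2\pi)^{-m/2}e^{-|p_x-v(x/N)|^2/2}.$$
The total entropy is $\cF_N=\cP_N+\cK_N[0]$. Its dissipation is a sum over edges,
$$\cD_N=N^{-d}\sum_{\{x,z\}}D_{xz},\qquad D_{xz}=\int\frac1f\,\big|(\pa_{p_x}-\pa_{p_z})f+(p_x-p_z)f\big|^2 .$$

We shall use two lower bounds. First, if $\max_x\E|\phi_x|\le N^C$ and $\E H<\infty$, then
\begin{equation}\label{eq:lowP}
\cP_N\ge c\av{|D\phi|^r}-C .
\end{equation}
This follows from Jensen's inequality on comparing $g$ with $e^{-H/2}(1+|\phi_0|)^{-m-1}$. Integration along a spanning tree shows that this function has integral at most $e^{CN^d}$.

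Second, let $a^\ell_x$ be the average of $a$ over $x+\{0,\dots,\ell-1\}^d$, with $\ell\le N$. Then
\begin{equation}\label{eq:lowK}
\av{|(p-v)^\ell|^2}\le4\,\cK_N[v]+2m\ell^{-d}.
\end{equation}
Indeed, the quadratic form $\sum_x|a_x^\ell|^2$ has eigenvalues in $[0,1]$ and trace $mN^d\ell^{-d}$. Therefore $\log\int\exp\big(\frac14\sum_x|(p-v)^\ell_x|^2\big)M_v\,dp\le\frac m2N^d\ell^{-d}$, and \eqref{eq:lowK} follows from the variational formula for relative entropy.

\begin{proposition}\label{prop:GL}
Assume \eqref{eq:diss}. Let $\phi$ solve \eqref{eq:GL}, with a smooth compactly supported initial density and $\E\|y^N(0)\|_2^2\le C$. Then, for $0<s<T$,
\begin{equation}\label{eq:apGL}
\sup_{t\le T}\E\|y^N(t)\|_2^2+\int_0^T\av{|D\phi|^r}\,dt\le C,\qquad\int_s^T\cI_N\,dt\le\frac{C}{sN^2}.
\end{equation}
The constants do not depend on the initial entropy.
\end{proposition}

\begin{proof}
By It\^o's formula and \eqref{eq:diss}, all moments of $\phi$ stay finite, and
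$$\frac12\frac d{dt}\E\|y^N\|_2^2+\av{V'(D\phi)\cdot D\phi}=m .$$
This gives the first bound. We have the classical identity $\cP_N'=-N^2\cI_N$, and $\cP_N\ge-C$ by \eqref{eq:lowP}. It is thus enough to prove $\cP_N(s)\le C/s$.

Put $M=1+\av{|D\phi|^r}$. Expanding the square in $\cI_N$ and integrating by parts gives
$$N^{-d}\sum_x\int\frac{|\pa_xg|^2}g\le\cI_N+2N^{-d}\,\E\,\Delta_\phi H\le\cI_N+CM .$$
Stam's inequality \cite{Stam} states that $\int g\log g\le\frac k2\log\big(\frac1{2\pi ek}\int|\na g|^2/g\big)$ for a probability density on $\R^k$. Hence $\cP_N\le C_1\cI_N^{1/2}+C_1M$.

Suppose $b=\cP_N(s)>0$. Then $\cP_N\ge b$ on $[0,s]$. The times at which $C_1M>b/2$ form a set of measure at most $C/b$. At almost all other times in $[0,s]$, we have $(1/\cP_N)'=N^2\cI_N/\cP_N^2\ge(2C_1)^{-2}$. Therefore $1/b\ge c\,(s-C/b)$, that is, $b\le C/s$.
\end{proof}

\begin{proposition}\label{prop:Newton}
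Let $(\phi,p)$ solve \eqref{eq:Newton} with $0<\gamma\le N$. Assume that the initial law has a density, finite mean energy, $\cF_N(0)\le C$ and $\E\|y^N(0)\|_2^2\le C$. Then
\begin{equation}\label{eq:ent}
\cF_N(t)+N\gamma\int_0^t\cD_N\,ds\le\cF_N(0).
\end{equation}
Moreover $\int_0^T\cD_N\,dt\le C/(N\gamma)$, and on $[0,T]$
\begin{equation}\label{eq:apN}
|\cP_N|+\cK_N[0]+\av{|D\phi|^r+|p|^2}+\E\|y^N\|_2^2\le C .
\end{equation}
\end{proposition}

\begin{proof}
Inequality \eqref{eq:ent} is classical. It can be obtained by alternating the Hamiltonian flow, which preserves $\cF_N$, with the Ornstein--Uhlenbeck flow in $p$, which dissipates it at rate $N\gamma\cD_N$. This splitting scheme converges in law with bounded second moments, and both functionals are lower semicontinuous under such convergence.

By \eqref{eq:lowP} and \eqref{eq:lowK} with $\ell=1$, the initial mean energy is $O(N^d)$. By It\^o's formula it grows by at most $CN^{d+1}\gamma t$. Thus $\E|\phi_x(t)|\le N^C$, and \eqref{eq:lowP} applies at all times in $[0,T]$. The bounds now follow from \eqref{eq:lowP}, \eqref{eq:lowK}, \eqref{eq:ent} and $\dot\phi_x/N=p_x$.
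\end{proof}

\subsection{The free energy}
Let $Q_n=\{0,\dots,n-1\}^d$, and call $Q_n^\circ=\{x\in Q_n:x-A\subset Q_n\}$ its set of free sites. Note that $0\notin Q_n^\circ$, and that $V(D\phi(x))$ involves a free site only if $x\in Q_n$. For $\phi:\Z^d\to\R^m$ put
$$H_n(\phi)=\sum_{x\in Q_n}V(D\phi(x)),\qquad[\phi]_n=\Big(n^{-d}\sum_{x\in Q_n}|D\phi(x)|^r\Big)^{1/r},$$
and
$$w_n(\phi)=-n^{-d}\log\int e^{-H_n(\psi)}\prod_{x\in Q_n^\circ}d\psi_x,\qquad\text{where }\psi=\phi\text{ outside }Q_n^\circ .$$
Let $\nu_n^\phi$ be the corresponding Gibbs probability measure for $\psi$. The number $w_n(\phi)$ is unchanged if we modify $\phi$ on $Q_n^\circ$ or add a constant to $\phi$.

\begin{lemma}\label{lem:wn}
For all $\phi$ and $\chi$, with constants independent of $n$,
\begin{gather}
-C\le w_n(\phi)\le C(1+[\phi]_n^r),\qquad\int[\psi]_n^r\,d\nu_n^\phi\le C'+Cw_n(\phi),\label{eq:w1}\\
w_n(\phi+\chi)-w_n(\phi)\le n^{-d}\int\big(H_n(\psi+\chi)-H_n(\psi)\big)\,d\nu_n^\phi,\label{eq:w2}\\
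|w_n(\phi+\chi)-w_n(\phi)|\le C\,(1+[\phi]_n+[\chi]_n)^{r-1}[\chi]_n .\label{eq:w3}
\end{gather}
\end{lemma}

\begin{theorem}\label{thm:W}
The limit $W(F)=\lim_nw_n(F)$ exists for every $F\in\R^{m\times d}$. The function $W$ is $C^1$ and quasiconvex, hence convex if $m=1$, and
\begin{equation}\label{eq:W}
c|F|^r-C\le W(F)\le C(1+|F|^r),\qquad|W'(F)|\le C(1+|F|)^{r-1}.
\end{equation}
For every $y\in C^2(\T;\R^m)$ and $v\in C(\T;\R^m)$, there are densities of $(\phi,p)$ with finite mean energy such that, as $N\to\infty$,
\begin{equation}\label{eq:wp}
\E\|y^N-y\|_2^2\to0,\qquad\cK_N[v]\to0,\qquad\limsup\cP_N\le\int_\T W(\na y)\,dX .
\end{equation}
\end{theorem}

We call such laws \emph{well prepared for $(y,v)$}. They play the role of local Maxwellians. Both statements are static and largely known \cite{KL}, so we prove them in the appendix.

\subsection{Solutions of the limit equations}
If $W$ is convex, then $W'$ is monotone and coercive by \eqref{eq:W}. By the theory of monotone operators \cite{Lions}, for each $y_0\in L^2(\T)$ equation \eqref{eq:par} has a unique weak solution
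\begin{equation}\label{eq:class}
y\in C([0,T];L^2(\T))\cap L^r(0,T;W^{1,r}(\T)),\qquad y(0)=y_0 .
\end{equation}

For \eqref{eq:el}, we call a compact set $K\subset\R^{m\times d}$ \emph{stable} if $W$ is $C^3$ in a neighbourhood of $K$ and, for some $c_0>0$,
\begin{equation}\label{eq:stable}
\int_{(0,1)^d}\big(W(F+\na\psi)-W(F)\big)\,dX\ge c_0\int_{(0,1)^d}|\na\psi|^2\,dX
\end{equation}
for all $F\in K$ and all Lipschitz $\psi$ vanishing on the boundary. This is the analogue for solids of the one-phase condition in \cite{OVY}. With $c_0=0$, inequality \eqref{eq:stable} always holds by Theorem \ref{thm:W}. With $c_0>0$ it implies the strict Legendre--Hadamard condition. Under that condition, if $W$ and the data are smooth, \eqref{eq:el} has a classical solution for a short time; see \cite{DH}.

If $m=1$, convexity and \eqref{eq:W} show that $K$ is stable as soon as $W$ is $C^3$ with $W''>0$ near $K$. At low temperature and small strain, regularity and convexity properties of the free energy are established in \cite{ABKM} for a large class of non-convex potentials. The following family, treated in the appendix, needs no smallness.

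\begin{proposition}\label{prop:example}
Let $m=d$, $A=\{e_1,\dots,e_d\}$ and $V(\xi)=\frac12|\xi|^2+U(\tr\xi)$, where $U\ge0$ is any $C^2$ function with $U''$ bounded. Let $I$ be the Legendre transform of $\lambda\mapsto\log\int e^{\lambda s-U(s)-s^2/2}ds$. Then
$$W(F)=\tfrac12\big(|F|^2-(\tr F)^2\big)+I(\tr F)+\mathrm{const}.$$
This function is smooth, and every compact set is stable.
\end{proposition}

This $W$ is not convex if $I''<1-1/d$ somewhere. For $d\ge2$, that happens when $U(s)+s^2/2$ has two deep and distant wells.

\section{Main results}\label{sec:main}

Our first result is global in time and makes no assumption on the phase diagram.

\begin{theorem}\label{thm:GL}
Assume that:
\begin{enumerate}
\item $V$ satisfies \eqref{eq:V} and \eqref{eq:diss};
\item $m=1$ or, more generally, $W$ is convex;
\item $\phi$ solves \eqref{eq:GL}, and $\E\|y^N(0)-y_0\|_2^2\to0$ for some $y_0\in L^2(\T)$.
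\end{enumerate}
Let $y$ be the solution \eqref{eq:class} of \eqref{eq:par}. Then, for every $t>0$,
$$\E\|y^N(t)-y(t)\|_2^2\longrightarrow0\qquad\text{as }N\to\infty .$$
\end{theorem}

For $m=1$ the theorem covers $V(\xi)=\sum_jU(\xi_j)$ with $U$ any non-constant polynomial that is bounded below, for instance a double well. It also covers the potentials $U(s)=-\log\big(qe^{-\kappa_1s^2/2}+(1-q)e^{-\kappa_2s^2/2}\big)$ of \cite{BK}, including the parameters at which two phases coexist.

\begin{theorem}\label{thm:el}
Assume that:
\begin{enumerate}
\item $V$ satisfies \eqref{eq:V}, and
\begin{equation}\label{eq:gamma}
N\gamma_N\to\infty,\qquad\gamma_N/N\to0;
\end{equation}
\item $y\in C^3([0,T]\times\T;\R^m)$ solves \eqref{eq:el}, and $\na y$ takes its values in a stable set;
\item $(\phi,p)$ solves \eqref{eq:Newton}, and its initial laws are well prepared for $(y(0),\pa_ty(0))$.
\end{enumerate}
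Then, for every $t\in[0,T]$, the laws at time $t$ are well prepared for $(y(t),\pa_ty(t))$. In particular, for every $\zeta\in C(\T)$,
$$\E\|y^N(t)-y(t)\|_2^2\to0,\qquad\E\Big|N^{-d}\sum_x\zeta(x/N)\,p_x(t)-\int_\T\zeta\,\pa_ty(t)\,dX\Big|\to0 .$$
\end{theorem}

\begin{remark}
Theorem \ref{thm:el} requires nothing of $W$ away from the strains of $y$, so the crystal may have phase transitions elsewhere. It says nothing once $y$ ceases to be classical. Neither theorem gives a rate of convergence.
\end{remark}

\section{Proof of Theorem \ref{thm:GL}}\label{sec:GL}

We describe the system as seen from a typical site. Let $\Omega$ be the set of $\phi:\Z^d\to\R^m$ with $\phi_0=0$, with the product topology, and let $(\tau_x\phi)_z=\phi_{x+z}-\phi_x$. Given a finite measure $\pi$ on $[0,T]$, define $\mu_N$ on $[0,T]\times\T\times\Omega$ by
$$\int\Gamma\,d\mu_N=\int N^{-d}\sum_x\E\,\Gamma\big(t,x/N,\tau_x\phi(t)\big)\,\pi(dt).$$
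Unless stated otherwise, $\pi$ is Lebesgue measure. By \eqref{eq:apGL} or \eqref{eq:apN}, the sequence $\mu_N$ is tight. We call its limit points \emph{local limits}.

A local limit $\mu$ has $(t,X)$-marginal $\pi\otimes dX$. It is \emph{homogeneous}, by which we mean that it is invariant under every $\tau_z$ and that $D\phi(0)\in L^r(\mu)$. Consider a continuous $\Gamma$ that depends on finitely many sites. Its integral passes to the limit if $\Gamma$ has growth of order less than $r$, and is lower semicontinuous if $\Gamma$ is bounded below.

Every homogeneous measure has a random \emph{tilt} $F$, defined by $Fe_j=\lim_k\phi_{ke_j}/k$. The limit exists a.e.\ and in $L^r(\mu)$ by the ergodic theorem. It is unchanged when finitely many coordinates are modified. It is also a.e.\ invariant under every $\tau_z$, because $(\tau_z\phi)_{ke_j}-\phi_{ke_j}$ is bounded in $L^r(\mu)$. Joining $0$ to $x$ by segments parallel to the axes, we obtain
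\begin{equation}\label{eq:sub}
\|\phi_x-Fx\|_{L^r(\mu)}=o(|x|)\qquad\text{as }|x|\to\infty .
\end{equation}
Let $\cJ$ be the $\sigma$-field generated by $(t,X,F)$. In integrals against $\mu$, the quantities $D\phi$ and $\na\phi$ are evaluated at the origin.

Both theorems rest on the following closure relations.

\begin{proposition}\label{prop:closure}
Let $\mu$ be a local limit of the solutions in Proposition \ref{prop:GL}, or of those in Proposition \ref{prop:Newton} under \eqref{eq:gamma}. Then
\begin{equation}\label{eq:closure}
\begin{gathered}
\mu[\na\phi\,|\,\cJ]=F,\qquad\mu[S(D\phi)\,|\,\cJ]=W'(F),\\
\mu[V'(D\phi)\cdot D\phi\,|\,\cJ]=W'(F):F+m .
\end{gathered}
\end{equation}
\end{proposition}

We first show that this implies Theorem \ref{thm:GL}.

\begin{proof}[Proof of Theorem \ref{thm:GL}]
Since $T$ is arbitrary, we take $t=T$. For fixed $N$, approximate $\phi(0)$ in mean square by random variables with smooth compactly supported densities. The solutions driven by the same noise converge in probability at time $T$. By Fatou's lemma and a diagonal choice, it suffices to treat initial laws as in Proposition \ref{prop:GL}. We may also assume that $\mu_N\to\mu$.

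Let $y_\kappa$ and $\Sigma_\kappa$ be the mollifications in $X$, at scale $\kappa$, of $y$ and $W'(\na y)$. For every $k$ we have $y_\kappa\in C([0,T];C^k)$ and $\Sigma_\kappa\in L^{r'}(0,T;C^k)$, where $r'=r/(r-1)$. Moreover $\pa_ty_\kappa=\Div\Sigma_\kappa$. Set $e_N=\frac12\av{|\phi/N-y_\kappa|^2}$. It\^o's formula, summation by parts and \eqref{eq:apGL} give, for fixed $\kappa$,
\begin{align*}
e_N(T)-e_N(0)=\int\Big(&m-V'(D\phi)\cdot D\phi+S(D\phi):\na y_\kappa\\
&+\Sigma_\kappa:(\na\phi-\na y_\kappa)\Big)\,d\mu_N+O(N^{-1}).
\end{align*}
The function $V'(\xi)\cdot\xi$ is bounded below, so its integral is lower semicontinuous. The other terms have growth of order less than $r$ and converge. For the last one, we approximate $\Sigma_\kappa$ in $L^{r'}(0,T;C(\T))$ by continuous functions. Using \eqref{eq:closure}, we find
$$\limsup_{N\to\infty}\big(e_N(T)-e_N(0)\big)\le-\int\big(W'(F)-\Sigma_\kappa\big):(F-\na y_\kappa)\,d\mu .$$
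As $\kappa\to0$, we have $\na y_\kappa\to\na y$ in $L^r$, $\Sigma_\kappa\to W'(\na y)$ in $L^{r'}$, and $y_\kappa(t)\to y(t)$ in $L^2$ for each $t$. Therefore
$$\limsup_{N\to\infty}\tfrac12\E\|y^N(T)-y(T)\|_2^2\le-\int\big(W'(F)-W'(\na y)\big):(F-\na y)\,d\mu .$$
The right-hand side is non-positive because $W$ is convex.
\end{proof}

Proposition \ref{prop:closure} will follow from three facts:
\begin{enumerate}
\item The free energy of a large cube depends on typical boundary values only through their tilt (Lemma \ref{lem:tilt}).
\item The dissipation forces every local limit to be a Gibbs state (Lemma \ref{lem:gibbs}).
\item Every Gibbs state satisfies \eqref{eq:closure} (Lemma \ref{lem:stress}).
\end{enumerate}

\subsection{(1) Dependence on the boundary values}

\begin{lemma}\label{lem:tilt}
If $\mu$ is homogeneous and $G\in\R^{m\times d}$, then $w_n(\phi+G)\to W(F+G)$ in $L^1(\mu)$.
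\end{lemma}

\begin{proof}
The law of $\phi+G$ is homogeneous with tilt $F+G$, so we may take $G=0$. Put $\chi_x=\phi_x-Fx$ and
$$\theta_x=\Big(1-\frac{\operatorname{dist}(x,\Z^d\setminus Q_n^\circ)}{\delta n}\Big)_+,\qquad0<\delta<1 .$$
Since $\theta=1$ outside $Q_n^\circ$, we have $w_n(\phi)=w_n(F+\theta\chi)$. For large $n$, the function $\theta$ is non-zero on a fraction at most $C\delta$ of $Q_n$. By shift invariance,
$$\int[\theta\chi]_n^r\,d\mu\le C\delta+\frac{C}{(\delta n)^r}\max_{|x|\le Cn}\|\chi_x\|_{L^r(\mu)}^r ,$$
and the last term tends to zero by \eqref{eq:sub}. From \eqref{eq:w3} and H\"older's inequality we get
$$\limsup_n\|w_n(\phi)-w_n(F)\|_{L^1(\mu)}\le C\delta^{1/r}.$$
Here $\delta$ is arbitrary. Finally, $w_n(F)\to W(F)$ in $L^1(\mu)$ by \eqref{eq:w1} and dominated convergence.
\end{proof}

\subsection{(2) Local equilibrium}
A homogeneous measure is a \emph{Gibbs state} if, for every $n$, the conditional law of $\phi$ given $t$, $X$ and the values outside $Q_n^\circ$ is $\nu_n^\phi$.

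Let $\Gamma$ be a smooth compactly supported function of finitely many coordinates of $\Omega$. For $z\ne0$, put $J_z\Gamma=\pa_z\Gamma-\Gamma\,\pa_zH$. This is a local function with growth of order $r-1$. To prove that $\mu$ is a Gibbs state, it is enough to check that
\begin{equation}\label{eq:ibp}
\int b(t,X)\,J_z\Gamma\,d\mu=0
\end{equation}
for all such $z$ and $\Gamma$, and all $b\in C_c^\infty((0,T)\times\T)$. Indeed, take for $\Gamma$ a function of the free coordinates times a function of the others. Then \eqref{eq:ibp} says that almost every conditional law, multiplied by $e^{H_n}$, has zero distributional gradient. That product is therefore a multiple of Lebesgue measure.

\begin{lemma}\label{lem:gibbs}
The local limits in Proposition \ref{prop:closure} are Gibbs states.
\end{lemma}

\begin{proof}
Consider first \eqref{eq:GL}, and suppose that $b$ vanishes for $t\le s$. Integration by parts, the Cauchy--Schwarz inequality and \eqref{eq:apGL} give
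$$\Big|\int b\,J_z\Gamma\,d\mu_N\Big|\le C\Big(\int_s^T\cI_N\,dt\Big)^{1/2}\longrightarrow0 .$$

For \eqref{eq:Newton}, the dissipation acts only on the velocities. Let $u\sim u'$, and let $\Psi$ be affine in $p$ with bounded coefficients depending on $\phi$. As in the estimate of the kinetic stress in \cite{KMT}, integration by parts gives
\begin{equation}\label{eq:gauss}
\Big|\E\big[(p_u-p_{u'})\Psi-(\pa_{p_u}-\pa_{p_{u'}})\Psi\big]\Big|\le(\E\Psi^2)^{1/2}D_{uu'}^{1/2}.
\end{equation}
Fix $z,z'\neq0$. Write $\Gamma_x=\Gamma(\tau_x\phi)$, $\Psi_x=\sum_u\pa_u\Gamma_x\cdot p_u$ and $\Delta p_u=\sum_{u'\sim u}(p_{u'}-p_u)$. It\^o's formula yields
\begin{align*}
\frac1N\frac d{dt}\E\big[\Gamma_x(p_{x+z}-p_{x+z'})\big]
&=\E\big[\Psi_x(p_{x+z}-p_{x+z'})\big]\\
&\quad-\E\big[\Gamma_x(\pa_{x+z}H-\pa_{x+z'}H)\big]\\
&\quad+\gamma\,\E\big[\Gamma_x(\Delta p_{x+z}-\Delta p_{x+z'})\big].
\end{align*}
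In the first term on the right, apply \eqref{eq:gauss} with $\Psi=\Psi_x$ along a path from $x+z$ to $x+z'$. This replaces the term by $\E[\pa_{x+z}\Gamma_x-\pa_{x+z'}\Gamma_x]$. In the third term, apply \eqref{eq:gauss} with $\Psi=\Gamma_x$, which does not depend on $p$. Now multiply by $b(t,x/N)$, average in $x$ and integrate in $t$. By Proposition \ref{prop:Newton},
$$\Big|\int b\,(J_z\Gamma-J_{z'}\Gamma)\,d\mu_N\Big|\le\frac CN+\frac{C(1+\gamma)}{\sqrt{N\gamma}},$$
which tends to zero by \eqref{eq:gamma}.

Thus $\int b\,J_z\Gamma\,d\mu$ does not depend on $z$. Sum it over $z\in Q_n^\circ$. Only boundedly many of the $\pa_z\Gamma$ are non-zero, and the interior forces cancel in $\sum_z\pa_zH$. The sum is therefore $O(n^{d-1})$, which proves \eqref{eq:ibp}.
\end{proof}

\subsection{(3) The stress of a Gibbs state}

\begin{lemma}\label{lem:stress}
Every Gibbs state $\mu$ satisfies \eqref{eq:closure}.
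\end{lemma}

\begin{proof}
Let $b\ge0$ be a bounded measurable function of $(t,X,F)$. It is shift invariant and does not depend on the free coordinates. The first identity follows from $\int b\,\phi_{e_j}\,d\mu=\int b\,k^{-1}\phi_{ke_j}\,d\mu$ on letting $k\to\infty$.

Next, take $\chi=G$ in \eqref{eq:w2} and integrate against $b\,d\mu$. The Gibbs property and shift invariance give
$$\int b\,\big(w_n(\phi+G)-w_n(\phi)\big)\,d\mu\le\int b\,\big(V(D\phi+DG)-V(D\phi)\big)\,d\mu .$$
By Lemma \ref{lem:tilt}, the left-hand side converges to $\int b\,(W(F+G)-W(F))\,d\mu$. This is the rigorous form of \eqref{eq:touch}. Replace $G$ by $\pm sG$, divide by $s$ and let $s\downarrow0$. Dominated convergence, justified by \eqref{eq:V} and \eqref{eq:W}, gives
$$\int b\,W'(F):G\,d\mu=\int b\,S(D\phi):G\,d\mu .$$

For the last identity, let $\chi_x=\phi_x-Fx$ and $\theta_x=\theta(x/n)$, where $\theta\in C_c^\infty((0,1)^d)$ has integral one. For large $n$, $\theta_x$ vanishes outside $Q_n^\circ$. At a free site $x$, integration by parts under $\nu_n^\phi$ gives $\int b\,\chi_x\cdot\pa_xH\,d\mu=m\int b\,d\mu$. Multiplying by $\theta_x$ and summing,
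$$\sum_{x\in Q_n}\int b\,V'(D\phi(x))\cdot D(\theta\chi)(x)\,d\mu=m\sum_x\theta_x\int b\,d\mu .$$
We have $|D(\theta\chi)(x)-\theta_xD\chi(x)|\le Cn^{-1}\sum_{a\in A}|\chi_{x+a}|$. By \eqref{eq:sub}, this tends to zero in $L^r(\mu)$, uniformly in $x\in Q_n$. Dividing by $n^d$ and using shift invariance, we obtain
$$\int b\,\big(V'(D\phi)\cdot D\phi-S(D\phi):F\big)\,d\mu=m\int b\,d\mu .$$
The second identity now gives the third.
\end{proof}

Lemmas \ref{lem:gibbs} and \ref{lem:stress} together prove Proposition \ref{prop:closure}.

\section{Proof of Theorem \ref{thm:el}}\label{sec:el}

Write $v=\pa_ty$, $\bar F=\na y$ and $\Sigma=W'(\bar F)$, so that
$$\pa_t\bar F=\na v,\qquad\pa_tv=\Div\Sigma,\qquad\pa_t\Sigma=W''(\bar F)\na v .$$
We use the notation
$$W(F|\bar F)=W(F)-W(\bar F)-W'(\bar F):(F-\bar F),\qquad\Phi(\xi)=|\xi|^2+|\xi|^r ,$$
and $Y_N=\E\|y^N-y\|_2^2$. The \emph{relative entropy} is
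$$\cR_N=\cK_N[v]+\cE_N,\qquad\cE_N=\cP_N-\av{W(\bar F)+\Sigma:(\na\phi-\bar F)} .$$
By \eqref{eq:apN}, the functions $Y_N$, $\cK_N[v]$ and $\cE_N$ are bounded on $[0,T]$, uniformly in $N$. Summation by parts gives
\begin{equation}\label{eq:EP}
\cE_N=\cP_N-\int_\T W(\bar F)\,dX+O\big(Y_N^{1/2}+N^{-1}\big).
\end{equation}
In particular $\limsup\cR_N(0)\le0$.

\subsection{The relative entropy inequality}

\begin{proposition}\label{prop:rel}
For $t\in[0,T]$,
\begin{align*}
\cR_N(t)\le\cR_N(0)&+\int_0^t\av{\na v:\big(S(D\phi)-\Sigma-W''(\bar F)(\na\phi-\bar F)\big)}\,ds\\
&+C(1+\gamma)/N .
\end{align*}
\end{proposition}

\begin{proof}
Since $\cK_N[v]=\cK_N[0]+\av{\frac12|v|^2-p\cdot v}$, we have
$$\cR_N=\cF_N-\av{p\cdot v}-\av{\Sigma:\na\phi}+\av{\tfrac12|v|^2-W(\bar F)+\Sigma:\bar F}.$$
The first term is controlled by \eqref{eq:ent}. For the others we use \eqref{eq:Newton}, summation by parts and \eqref{eq:apN}. Up to errors of order $(1+\gamma)/N$,
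\begin{align*}
\frac d{dt}\av{p\cdot v}&=\av{p\cdot\Div\Sigma-S(D\phi):\na v},\\
\frac d{dt}\av{\Sigma:\na\phi}&=\av{\pa_t\Sigma:\na\phi-p\cdot\Div\Sigma},\\
\frac d{dt}\av{\tfrac12|v|^2-W(\bar F)+\Sigma:\bar F}&=\av{\pa_t\Sigma:\bar F-\Sigma:\na v}.
\end{align*}
The alignment term is part of the error, because the discrete Laplacian of $v(x/N)$ is $O(N^{-2})$. The terms containing $p$ cancel, and the result follows from the symmetry of $W''$.
\end{proof}

To close the estimate we need four facts:
\begin{enumerate}
\item In the limit, the relative flux is bounded by $\Phi(F-\bar F)$ (Lemma \ref{lem:flux}).
\item In the limit, $\cE_N$ dominates $W(F|\bar F)$ (Lemma \ref{lem:min}).
\item After integration, $W(F|\bar F)$ dominates $\Phi(F-\bar F)$, up to $Y_N$ (Lemma \ref{lem:coer}).
\item $Y_N$ is controlled by $\cK_N[v]$ (Lemma \ref{lem:Y}).
\end{enumerate}
In the first three, $\mu$ is a local limit, and limits in $N$ are taken along a sequence for which $\mu_N\to\mu$.

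\subsection{(1) Control of the relative flux}

\begin{lemma}\label{lem:flux}
Let $\pi$ be Lebesgue measure. For every $s\in[0,T]$,
$$\limsup_N\cR_N(s)\le C\int_{\{t\le s\}}\Phi(F-\bar F)\,d\mu .$$
\end{lemma}

\begin{proof}
The integrand in Proposition \ref{prop:rel} has growth of order less than $r$. By \eqref{eq:closure}, the integral converges to
$$\int_{\{t\le s\}}\na v:\big(W'(F)-W'(\bar F)-W''(\bar F)(F-\bar F)\big)\,d\mu .$$
The expression in parentheses is bounded by $C\Phi(F-\bar F)$. For $F$ close to $\bar F$ this follows from the $C^3$ regularity of $W$, and otherwise from \eqref{eq:W}.
\end{proof}

\subsection{(2) The minimization principle}

\begin{lemma}\label{lem:min}
For any finite measure $\pi$,
$$\liminf_N\int\cE_N\,d\pi\ge\int W(F|\bar F)\,d\mu .$$
\end{lemma}

\begin{proof}
Fix $t$ and a large $n$, and let $N\ge n^2$. Place $\lfloor N/n\rfloor^d$ adjacent disjoint cubes $x_i+Q_n$ in $\T_N$. Let $\Lambda$ be the complement of their free sites, so that $|\Lambda|\le CN^d/n$. Let $g_\Lambda$ be the density of $(\phi_x)_{x\in\Lambda}$. Given these values, compare the conditional law of the remaining ones with the product of the Gibbs measures of the cubes. Since relative entropy is non-negative and $V\ge-C$,
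\begin{equation}\label{eq:cond}
N^d\cP_N\ge\int g_\Lambda\log g_\Lambda+n^d\sum_i\E\,w_n(\tau_{x_i}\phi)-CnN^{d-1}.
\end{equation}

The set $\Lambda$ contains every $x_i$. It therefore carries a spanning tree whose edges have length at most $Cn$. Compare $g_\Lambda$ with the density proportional to
$$(1+|\phi_{x_1}|)^{-m-1}\prod_{\{x,z\}\text{ in the tree}}(1+|\phi_x-\phi_z|)^{-m-1}.$$
This gives
$$-\int g_\Lambda\log g_\Lambda\le C|\Lambda|+C\log N+C\sum_{\{x,z\}}\E\log(1+|\phi_x-\phi_z|).$$
By \eqref{eq:apN}, the sum of $\E|\phi_x-\phi_z|$ over all pairs at distance at most $Cn$ is at most $Cn^{d+1}N^d$. We use $\log(1+a)\le\log L+a/L$ with $L=n^{d+2}$. The right-hand side above is then at most $CN^dn^{-1}\log n+C\log N$.

Insert this in \eqref{eq:cond}, average over all translates of the family of cubes, and integrate against $\pi$. Since $w_n$ is continuous and bounded below,
$$\liminf_N\int\cP_N\,d\pi\ge\int w_n(\phi)\,d\mu-\frac{C\log n}n .$$
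By Lemma \ref{lem:tilt}, the right-hand side tends to $\int W(F)\,d\mu$ as $n\to\infty$. The remaining terms of $\cE_N$ converge, because $\mu[\na\phi\,|\,\cJ]=F$ holds for every homogeneous measure.
\end{proof}

\subsection{(3) Coercivity}
For $m\ge2$, the function $W(F|\bar F)$ can be negative. We have to use that $F$ arises as a limit of gradients. The first step below is a G\aa rding inequality of the kind proved in \cite{KS}. The last one follows the idea of the decomposition lemma in \cite{FMP}.

\begin{lemma}\label{lem:coer}
For any finite measure $\pi$, with constants independent of $\pi$,
$$\int W(F|\bar F)\,d\mu\ge c\int\Phi(F-\bar F)\,d\mu-C\limsup_N\int Y_N\,d\pi .$$
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that for every $t$ and every Lipschitz $z:\T\to\R^m$,
\begin{equation}\label{eq:garding}
\int_\T W(\bar F+\na z|\bar F)\,dX\ge c\int_\T\Phi(\na z)\,dX-C\min\{1,\|z\|_1^2\}.
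\end{equation}
Let $K$ be the stable set, and write $R(G,\xi)=W(G+\xi|G)$ for $G\in K$. We use Taylor's formula for small $\xi$ and \eqref{eq:W} for the other $\xi$. For $G,G'\in K$ close to each other, this gives
\begin{gather*}
c|\xi|^r-C|\xi|^2\le R(G,\xi)\le C\Phi(\xi),\qquad R(G,\xi)\ge c\Phi(\xi)-C,\\
|R(G,\xi)-R(G',\xi)|\le C|G-G'|\,\Phi(\xi).
\end{gather*}
The bound $R\ge c\Phi-C$ proves \eqref{eq:garding} when $\|z\|_1\ge1$. The first lower bound and \eqref{eq:stable} give $\int R(G,\na\psi)\ge c_1\int\Phi(\na\psi)$ on any cube, for $\psi$ vanishing on its boundary.

Now let $\|z\|_1\le1$. Divide $\T$ into cubes of side $h$. Let $\theta$ be the minimum of $1$ and $(\delta h)^{-1}$ times the distance to their faces, and let $E=\{\theta<1\}$. By translating the grid, we can arrange that $\int_E\Phi(\na z)\le2d\delta\int_\T\Phi(\na z)$. Freezing $\bar F$ on each cube and fixing $h$ small, we get
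$$\int_\T R(\bar F,\na(\theta z))\ge(c_1-Ch)\int_\T\Phi(\na(\theta z))\ge\frac{c_1}2\int_{\T\setminus E}\Phi(\na z).$$
Replacing $\theta z$ by $z$ on the left costs at most $C\int_E\Phi(\na z)+C_\delta\int_\T\Phi(z)$. For $\delta$ small, it follows that
$$\int_\T R(\bar F,\na z)\ge\frac{c_1}4\int_\T\Phi(\na z)-C\int_\T\Phi(z).$$
Finally, $\|z\|_q^q\le\epsilon\|\na z\|_q^q+C_\epsilon\|z\|_1^q$ for $q=2$ and $q=r$. This proves \eqref{eq:garding}.

\emph{Step 2.} Let $y^{N,\ell}(t,X)$ be the average of $y^N(t)$ over $X+[0,\ell/N)^d$. With $x=\lfloor NX\rfloor$, its $j$th partial derivative is a convex combination of the quotients $(\phi_{x+u+\ell e_j}-\phi_{x+u})/\ell$, $|u|_\infty\le\ell$. The weights depend only on $NX-x$. Under $\mu$, these quotients converge to $Fe_j$ in $L^r$ as $\ell\to\infty$, uniformly in $u$.

We may therefore choose $\ell_N\to\infty$ so slowly that $z_N=y^{N,\ell_N}-y$ has the following properties. The law of $(t,X,\na z_N)$ under $\pi\otimes dX\otimes\mathbb P$ converges to the law of $(t,X,F-\bar F)$ under $\mu$. Moreover, uniformly in $t$,
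$$\E\|\na z_N\|_r^r\le C,\qquad\E\|z_N\|_2^2\le2Y_N+o(1).$$

\emph{Step 3.} The functions $|\na z_N|^r$ need not be uniformly integrable, so we truncate. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. The Lipschitz truncation lemma \cite{AF} states that for $z\in W^{1,r}(\T)$ and $L\ge1$ there is a function $z^L$ with $|\na z^L|\le C_2L$, such that $\na z^L=\na z$ a.e.\ outside $E_L=\{\mathcal M|\na z|>L\}$. By Poincar\'e's inequality and the maximal inequality, after adding a constant to $z^L$ we have
$$\|z^L-z\|_1\le C\int_{E_L}\mathcal M|\na z|\,dX\le CL^{1-r}\|\na z\|_r^r .$$
Let $\Gamma(t,X,\xi)=R(\bar F,\xi)-c\Phi(\xi)$, with $c$ as in \eqref{eq:garding}. Let $\Gamma_L$ be $\Gamma$ times a continuous cutoff that equals one for $|\xi|\le C_2L$ and zero for $|\xi|\ge2C_2L$. We apply \eqref{eq:garding} to $z^L$, and use $|\Gamma_L|\le CL^r$ and $\min\{1,(a+b)^2\}\le2a^2+2b$. This gives
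$$\int_\T\Gamma_L(t,X,\na z)\,dX\ge-C\|z\|_2^2-CL^{1-r}\|\na z\|_r^r-CL^r|E_L| .$$

Take $z=z_N$ and integrate against $\pi\otimes\mathbb P$. Along a subsequence, the law of $\mathcal M|\na z_N|$ converges to a measure $\lambda$ on $[0,\infty)$ with finite $r$th moment. Hence
\begin{align*}
\int\Gamma_L(t,X,F-\bar F)\,d\mu\ge&-C\limsup_N\int Y_N\,d\pi\\
&-CL^{1-r}\pi([0,T])-CL^r\lambda([L,\infty)).
\end{align*}
The last two terms vanish as $L\to\infty$, and the left-hand side converges by dominated convergence.
\end{proof}

\subsection{(4) The displacement}

\begin{lemma}\label{lem:Y}
For $t\in[0,T]$, we have $Y_N(t)\le C\int_0^t\cK_N[v]\,ds+o(1)$ as $N\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:apN}, $Y_N\le C\av{|(\phi/N-y)^\ell|^2}+C\ell^2/N^2$. The time derivative of $(\phi/N-y)^\ell$ is $(p-v)^\ell$. Thus \eqref{eq:lowK} gives
$$Y_N(t)\le CY_N(0)+C\int_0^t\cK_N[v]\,ds+C\ell^{-d}+C\ell^2N^{-2}.$$
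We take $\ell=\lfloor\sqrt N\rfloor$.
\end{proof}

\subsection{Conclusion of the proof}
From any subsequence, extract a further one along which $\mu_N\to\mu$, with $\pi$ Lebesgue measure. Define the bounded non-decreasing functions
$$a(s)=\int_{\{t\le s\}}\Phi(F-\bar F)\,d\mu,\qquad k(s)=\limsup_N\int_0^s\cK_N[v]\,dt .$$
Lemmas \ref{lem:flux} and \ref{lem:Y} give
$$\limsup_N\cR_N(t)\le Ca(t),\qquad\limsup_NY_N(t)\le Ck(t).$$
We apply Lemmas \ref{lem:min} and \ref{lem:coer} to Lebesgue measure on $[0,s]$. With Fatou's lemma, they give
$$\liminf_N\int_0^s\cE_N\,dt\ge c\,a(s)-C\int_0^sk(t)\,dt .$$
Since $\cK_N[v]=\cR_N-\cE_N$, we arrive at
$$k(s)+c\,a(s)\le C\int_0^s\big(a(t)+k(t)\big)\,dt .$$
Gronwall's lemma shows that $a=k=0$. The subsequence was arbitrary, so $Y_N(t)\to0$ and $\limsup_N\cR_N(t)\le0$ along the whole sequence, for every $t$.

Now apply Lemmas \ref{lem:min} and \ref{lem:coer} with $\pi=\delta_t$, again along subsequences. They give $\liminf_N\cE_N(t)\ge0$. Since $\cK_N[v]\ge0$, both $\cK_N[v]$ and $\cE_N$ tend to zero at time $t$. In view of \eqref{eq:EP}, this proves \eqref{eq:wp} at time $t$. The convergence of the momentum follows from \eqref{eq:lowK}. \qed

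\appendix

\section{Properties of the free energy}\label{app}

\subsection{Proof of Lemma \ref{lem:wn}}
The affine map from the free coordinates to $(\psi_{x+e_1}-\psi_x)_{x\in Q_n^\circ}$ is triangular, with Jacobian of modulus one. By \eqref{eq:V}, it follows that $\int e^{-H_n/2}\,d\psi\le e^{Cn^d}$. As $H_n\ge-Cn^d$, this gives $w_n\ge-C$. Restricting the integral to $\psi_x-\phi_x\in[0,1]^m$ gives the upper bound on $w_n$. By Jensen's inequality,
$$\frac12\int H_n\,d\nu_n^\phi\le\log\int e^{H_n/2}\,d\nu_n^\phi\le n^d\big(C+w_n(\phi)\big),$$
which completes \eqref{eq:w1}.

The change of variables $\psi\mapsto\psi+\chi$ shows that
$$w_n(\phi+\chi)-w_n(\phi)=-n^{-d}\log\int e^{H_n(\psi)-H_n(\psi+\chi)}\,d\nu_n^\phi .$$
Jensen's inequality gives \eqref{eq:w2}. Next we use $|V(\xi+\eta)-V(\xi)|\le C(1+|\xi|+|\eta|)^{r-1}|\eta|$ in \eqref{eq:w2}, together with H\"older's inequality and \eqref{eq:w1}. This gives one half of \eqref{eq:w3}. Exchanging $\phi$ and $\phi+\chi$ gives the other. \qed

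\subsection{Proof of Theorem \ref{thm:W}}
\emph{A trial measure.} Let $y$ be of class $C^2$ and $\bar\phi_x=Ny(x/N)$. We work either on $\T_N$, where all sites are integrated, or on $Q_N$, where the sites outside $Q_N^\circ$ are frozen at $\bar\phi$. In both cases $H$ denotes the energy of the region.

Place $\lfloor N/n\rfloor^d$ disjoint cubes $x_i+Q_n$ in the region. At the integrated sites that are not free in any cube, let the $\chi_x$ be independent and uniform on $[0,1]^m$. Set $\chi_x=0$ elsewhere. Start from $\bar\phi+\chi$, and resample the free sites of each cube from its Gibbs measure. The resulting density $g$ satisfies
$$\int g\,(\log g+H)=n^d\sum_i\E\,w_n\big(\tau_{x_i}(\bar\phi+\chi)\big)+O(nN^{d-1}).$$
In the seminorm $[\,\cdot\,]_n$, the field $\tau_{x_i}(\bar\phi+\chi)$ is within $C(n/N+n^{-1/r})$ of the linear map $\na y(x_i/N)$. By \eqref{eq:w3},
\begin{equation}\label{eq:trial}
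\limsup_{N\to\infty}N^{-d}\int g\,(\log g+H)\le\int_{(0,1)^d}w_n(\na y)\,dX+Cn^{-1/r}.
\end{equation}
On $Q_N$, the Gibbs variational principle gives $w_N(\bar\phi)\le N^{-d}\int g\,(\log g+H)$.

\emph{Existence and growth.} For $y=FX$ we obtain $\limsup_Nw_N(F)\le w_n(F)+Cn^{-1/r}$. Hence $w_n(F)$ converges, and the convergence is locally uniform by \eqref{eq:w3}. The upper bound on $W$ follows from \eqref{eq:w1}. If $\psi=F$ outside $Q_n^\circ$, then $\na\psi$ has mean $F$ on $Q_n$, so $|F|\le C[\psi]_n$. The moment bound in \eqref{eq:w1} then gives the lower bound on $W$.

\emph{Quasiconvexity.} Take $y=FX+\psi(X)$ with $\psi\in C_c^\infty((0,1)^d)$. Then $w_N(\bar\phi)=w_N(F)$ for large $N$. Letting $n\to\infty$ in \eqref{eq:trial} gives $W(F)\le\int W(F+\na\psi)\,dX$. A continuous quasiconvex function is convex along rank-one lines \cite{Dac}. In particular, $W$ is convex if $m=1$.

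\emph{Regularity.} We argue as for quasiconvex envelopes in \cite{BKK}. Adding \eqref{eq:w2} for $\chi=G$ and $\chi=-G$, and using \eqref{eq:V} and \eqref{eq:w1}, we find
$$W(F+G)+W(F-G)-2W(F)\le C(1+|F|+|G|)^{r-2}|G|^2 .$$
Thus, on each ball, $W-C|F|^2$ is concave for some $C$. Since $W$ is also convex in each entry of $F$, all its partial derivatives exist everywhere. A concave function with this property is $C^1$, so $W$ is $C^1$. The bound on $W'$ follows from \eqref{eq:w3}.

\emph{Well-prepared laws.} Use the trial measure on $\T_N$, with $n=n_N\to\infty$ slowly. Take $p$ independent of $\phi$, with density $M_v$. Then $\cK_N[v]=0$, and \eqref{eq:trial} gives the bound on $\cP_N$. By \eqref{eq:w1}, $\av{|D\phi|^r}\le C$. Every site is within $n$ steps in the direction $-e_1$ of a site where $|\phi-\bar\phi|\le C$. Hence $\E\|y^N-y\|_2^2\le Cn^2/N^2\to0$. \qed

\subsection{Proof of Proposition \ref{prop:example}}
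We construct one Gibbs state for each tilt and apply Lemma \ref{lem:stress}. Write $\Div\psi=\tr\na\psi$, and let $q_j=e^{ik_j}-1$ for a frequency $k$. Given a periodic $\psi$ of mean zero, split $\hat\psi(k)$ into its components parallel and orthogonal to $\bar q$. This gives $\psi=\psi^L+\psi^T$, where $\Div\psi^T=0$, the field $\psi^L$ is in linear bijection with the mean-zero function $\Div\psi$, and
\begin{equation}\label{eq:helm}
\sum_x|\na\psi|^2=\sum_x(\Div\psi)^2+\sum_x|\na\psi^T|^2 .
\end{equation}

Fix $F$ and let $\lambda=I'(\tr F)$. Let $(s_x)_{x\in\T_N}$ be independent, with density proportional to $e^{\lambda s-U(s)-s^2/2}$. Then $\E s_x=\tr F$, and integration by parts gives $\E\,U'(s_x)=\lambda-\tr F$. Let $\bar s$ be the average of the $s_x$, and define $\psi^L$ by $\Div\psi^L=s-\bar s$. Let $\psi^T$ be an independent divergence-free Gaussian field with weight $\exp(-\frac12\sum_x|\na\psi^T|^2)$. Finally put
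$$\phi_x=F_Nx+\psi_x,\qquad F_N=F+d^{-1}(\bar s-\tr F)\,\mathrm{Id},$$
so that $\tr\na\phi(x)=s_x$.

By \eqref{eq:helm}, the conditional density of $\psi$ given $\bar s$ is proportional to $e^{-H(\phi)}$. Hence any limit point of the laws of $\tau_0\phi$ satisfies \eqref{eq:ibp}, with $t$ and $X$ as dummy variables, and is a Gibbs state. The unitary Fourier coefficients of $\na\psi$ have bounded variance, so $\E|\psi_{ne_j}-\psi_0|^2\le Cn$ for $n\le N$. The tilt of this Gibbs state is therefore $F$. Since $S(\xi)=\xi+U'(\tr\xi)\,\mathrm{Id}$, Lemma \ref{lem:stress} gives
$$W'(F)=F+\big(I'(\tr F)-\tr F\big)\,\mathrm{Id}.$$
This is the stated formula for $W$.

The function $I$ is smooth, $I''>0$, and $I(s)\ge s^2/2-C$ because $U\ge0$. For $s$ in a compact set and all $\sigma$, we thus have $I(s+\sigma)-I(s)-I'(s)\sigma\ge c\sigma^2$ with some $c\in(0,\frac12]$. If $\psi$ vanishes on the boundary of the unit cube, then $\int(\Div\psi)^2\le\int|\na\psi|^2$. Consequently,
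\begin{align*}
\int\big(W(F+\na\psi)-W(F)\big)&\ge\frac12\int\big(|\na\psi|^2-(\Div\psi)^2\big)+c\int(\Div\psi)^2\\
&\ge c\int|\na\psi|^2 ,
\end{align*}
which is \eqref{eq:stable}. \qed

\end{document}
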